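# Fully Dynamic Approximate Distance Oracle for Minor-Free Graphs in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fully dynamic $(1+\epsilon)$-approximate distance oracle estimates distances in a graph while its edges are inserted and deleted. For undirected planar graphs, the time per operation has fallen from $\tilde O(n^{2/3})$ (Klein and Subramanian, 1998) to $\tilde O(\sqrt n)$ (Abraham, Chechik and Gavoille, STOC 2012) and then to $n^{o(1)}$ (Filtser, Goranci, Patel and Probst Gutenberg, FOCS 2024). Whether polylogarithmic time is possible has remained open.

We show that it is, and not only in planar graphs. For $K_h$-minor-free graphs with integer weights in $[1,\Phi]$, we give an oracle with amortized update and query time $\mathrm{poly}(h,\log(n\Phi),1/\epsilon)$. It is randomized and works against an oblivious adversary. It needs no embedding or decomposition of the graph.

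## 1 Introduction

The networks that motivate distance oracles change over time: roads close, links are added, and travel times vary. A *fully dynamic* oracle supports edge insertions, edge deletions and distance queries, which arrive online. For forests, dynamic trees [ST83] handle every operation in logarithmic time. For planar graphs, exact answers require $n^{1/2-o(1)}$ time per operation under the APSP conjecture [AD16]. Approximate answers are not subject to this bound.

**Question 1.** *Do edge-weighted undirected planar graphs admit a fully dynamic $(1+\epsilon)$-approximate distance oracle with polylogarithmic update and query time?*

Klein and Subramanian [KS98] obtained $\tilde O(n^{2/3})$ time, which Abraham, Chechik and Gavoille [ACG12] improved to $\tilde O(\sqrt n)$. Abboud and Dahlgaard [AD16] described polylogarithmic time as a would-be major breakthrough. To our knowledge, the best bound is the $n^{o(1)}$ of Filtser, Goranci, Patel and Probst Gutenberg [FGPP24]. Their structure also underlies a recent $n^{o(1)}$-time dynamic minimum cut oracle [FGMPP26].

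Polylogarithmic bounds are known in weaker models. Abraham et al. [ACDGW16] allow weight changes that keep all distances within a small factor of their original values. If the whole sequence of operations is known in advance, polylogarithmic time is possible in planar graphs [CKT22] and in minor-free graphs [CC25].

We answer Question 1 positively, for every excluded minor.

**Theorem 1.** *Let $\epsilon\in(0,1)$. Let $G$ be an undirected $n$-vertex graph with integer weights in $[1,\Phi]$ that remains $K_h$-minor-free under edge insertions and deletions. There is a randomized online data structure that processes any fixed sequence of $N\le\mathrm{poly}(n)$ updates and distance queries with the following guarantees, with high probability. Every answer for a pair $(x,y)$ lies in $[d_G(x,y),(1+\epsilon)d_G(x,y)]$. The total time, including preprocessing, is*
$$(n+N)\cdot\mathrm{poly}(h,\log(n\Phi),1/\epsilon).$$

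The degree of the polynomial is a large absolute constant, which we have not optimized. The case $h=5$ covers planar graphs, including updates that force a change of embedding. Our bounds are amortized and assume that the operations are independent of the random bits, whereas the emulator approach of [FGPP24, FGMPP26] is deterministic.

**Model of computation.** We use the word RAM. All numbers have $\mathrm{poly}(h,\log(n\Phi),1/\epsilon)$ bits. Dictionaries are balanced search trees that store only non-default entries.

### 1.1 Techniques

We work scale by scale, as in the static oracle of Le and Wulff-Nilsen [LW21]. They obtain multiplicative stretch from one structure with *additive* error per distance scale, localized by a sparse cover. Each structure is *restricted* to a set of terminals, and its size depends on that set rather than on the surrounding graph. This is what allows them to sum the cost over all scales.

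We prove an analogous bound on the *number of changes* of a dynamic structure. Each of our scales builds shortcuts out of the shortcuts of the previous scale. Normally, one change to the input of a scale causes several changes to its output, and these factors multiply over the scales. Our additive restricted structure spends time on every input, but the number of outputs it creates depends only on its terminals and on actual failures. Hence the costs of the scales add.

This requires a sparse cover that itself changes rarely. We keep logarithmically many delayed copies of $G$, each of which only loses edges during an epoch. In such a graph, random shifts bring each vertex close to only polylogarithmically many centers over the whole epoch. A smaller scale supplies the distances needed to maintain the cover.

### 1.2 Related Work

**General graphs.** Haeupler, Long and Saranurak [HLS24] achieve update time $n^{\rho}$ with stretch $2^{\mathrm{poly}(1/\rho)}$.

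**Borrowed ideas.** Dyadic epochs go back to Bentley and Saxe [BS80]. Random shifts are due to Miller, Peng and Xu [MPX13], and Forster and Goranci [FG19] exploited their stability under deletions. Our separator argument is a randomized form of that of Plotkin, Rao and Smith [PRS94]. Bypassing low-ranked vertices is the idea of contraction hierarchies [GSSD08], and Chang and Conroy [CC25] use static low-congestion paths between separators. Section 4.1 uses multiplicative weights. Section 5.3 combines Even–Shiloach trees [ES81] with a closure argument in the spirit of Drange et al. [DDF+16].

## 2 Proof Overview

**Step 1: Labelled graphs.** A multigraph is *$(W,r)$-labelled* if each vertex $x$ has a set $\mathrm{Lab}(x)$ of at most $W$ vertices such that every walk with at most $r$ edges contains a vertex lying in the labels of both of its ends. We call that vertex a *hub* of the walk. Subgraphs inherit this property. Labels appear only in the analysis.

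Apart from bounding the number of edges, minor-freeness is used only through the next lemma, which is proved in Appendix A.

**Lemma 1.** *Let $G$ be $K_h$-minor-free and let $Q$ be a multigraph on $V(G)$. Suppose that each edge $f$ of $Q$ has a path $P_f$ in $G$ between its ends, and a set $Z_f$ of at most $\Delta$ vertices. Suppose that whenever $P_f$ meets $P_{f'}$, either $Z_f$ contains an end of $f'$ or $Z_{f'}$ contains an end of $f$. Then for every $r$, the graph $Q$ is $(W,r)$-labelled with $W=\mathrm{poly}(h,\Delta,r,\log n)$.*

**Step 2: Shortcuts with few changes.** Let $Q$ be a dynamic multigraph with positive integer weights, possibly with loops.

- A *turn* is a two-edge walk $x,z,y$ with a positive integer weight of its own. Its *middle* is $z$. Edges that occur in turns have weight at most $B$.
- A *step* is an edge or a turn. A *track* is a sequence of steps forming a walk, and it can be used in either direction. Its weight is the sum of the weights of its steps.
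- A vertex is *interior* to a track if it occurs in the underlying walk at a position other than the first or the last.
- To *cut* a track at the middle of a turn, we first replace the turn by its two edges. Thus any cut adds at most $2B$ to the total weight.
- A deleted edge *dies*, as do the turns that use it. A *strike* kills any set of turns with a common middle. A track is *live* if none of its steps has died.

In the application, a turn is a short path of $G$ passing near a cluster center $z$, and $B$ is the cost of a detour to $z$.

**Theorem 2.** *Let $Q$ be an initially edgeless multigraph on at most $2^\ell$ vertices. It undergoes edge insertions, edge deletions, strikes, queries, and arrivals of* inputs*, which are live tracks of weight at most $S$. Call insertions and queries* ticks*. Suppose that there are at most $2^\ell$ ticks and that $Q$ is $(W,2S)$-labelled after each one.*

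*For some $P=\mathrm{poly}(\ell,S,W)$, we can deterministically maintain a set $\Gamma$ of live tracks, each of weight at most $S$, such that:*

*(a) Suppose a concatenation of $H$ live inputs joins $x$ to $y$ and has weight $w$, where $w':=w+80H\ell^4B\le S$. Then a concatenation of at most $(2\ell+1)^2$ tracks of $\Gamma$ joins $x$ to $y$ with weight at most $w'$, and a query $(x,y)$ returns a track of weight at most $w'$. Any returned track is live and joins $x$ to $y$.*

*(b) Every vertex is interior to at most $P$ tracks of $\Gamma$.*

*(c) Let $U$ be the number of ticks, deletions and strikes. At most $PU$ tracks ever enter $\Gamma$, regardless of the number of inputs. The total time is at most $P\cdot(U+\#\text{inputs})$.*

If there are no turns and each edge of weight at most $S$ is an input, then $B=0$. In that case Theorem 2 gives an *exact oracle* for shortest paths of weight at most $S$.

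**Step 3: The oracle.** At each scale, $Q$ consists of graph edges and of edges joining vertices to nearby centers. The inputs come from the set $\Gamma$ of the previous scale. We bound $U$ directly in terms of the operations on $G$, without reference to the number of inputs.

## 3 Preliminaries

Logarithms are base 2. An edge that is deleted and later reinserted counts as a new edge. We regard a set of tracks as a weighted multigraph, with one edge per track.

**Lemma 2.** *A sequence of items with values in $\{0,\dots,\ell\}$ can be split into at most $2\ell+1$ consecutive parts with the following property. If the largest value in a part is $j$, then each of its two boundaries is adjacent to an item of value at least $j$.*

*Proof.* Split before each item that exceeds all earlier items, and after each item that exceeds all later items. ∎

**Lemma 3** (after [MPX13])**.** *Fix finitely many reals $d_c$. Let the $\sigma_c$ be independent, with $\Pr[\sigma_c=k]=2^{-k-1}$ for $k=0,1,\dots$. The probability that more than $m$ of the values $d_c-\sigma_c$ are within $8$ of their minimum is at most $(1-2^{-9})^m$.*

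*Proof.* Order the values, breaking ties by index. Condition on the set of the first $m$ indices and on the shifts of all other indices. Each of the $m$ remaining shifts is then conditioned only on reaching some threshold. By memorylessness, each independently exceeds its threshold by at least 9 with probability $2^{-9}$. If one does, the minimum is at least 9 below the $(m+1)$-st value. ∎

## 4 Additive Restricted Shortcuts

We prove Theorem 2. We first rank vertices online, then construct a structure restricted to terminals in a graph that only loses edges, and finally allow insertions.

### 4.1 Ranking the vertices

Fix a $(W,2S)$-labelled graph with at most $2^\ell$ vertices. Each vertex $v$ has a *rank* $\lambda(v)$, which starts at 0 and only increases.

A vertex $x$ may *observe* $y$ along an $x$–$y$ walk with at most $2S$ edges, provided that no vertex of the walk has rank above $\lambda(y)$. The pair $(y,\lambda(y))$ then becomes a *record* of $x$. Let $\mathrm{Seen}(x)$ be the set of vertices in the records of $x$.

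**Lemma 4.** *Ranks can be raised online so that they never exceed $\ell$ and no vertex ever has more than $A=O(SW^2\ell^2)$ records. Ranks change only when a new record is made, and only on the observed walk.*

*Proof.* Set
$$M=10(2S+1)W,\quad F=5WM(\ell+1),\quad N_a=2^{\ell-a},\quad \theta_a=M^2/N_a.$$
Each vertex has a *mass*, initially $2^{-\ell}$, and an *$a$-load* for each $a$, initially 0. When $x$ makes a new record $(y,a)$, do the following.

1. Add the mass of $x$ to the $a$-load of each vertex of the walk.
2. Promote to rank $a+1$ every vertex of the walk whose $a$-load reaches $\theta_a$.
3. Multiply the mass of $x$ by $1+1/F$.

We claim that the total mass is at most 2 and that at most $N_a$ vertices ever have rank $a$. Assume that this holds just before some record is made. Let $E_a$ be the sum of the masses used in Step 1 over all records of rank $a$, including this one.

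For a vertex $z$, let $\omega_z$ be the total mass of the vertices whose labels contain $z$. Let $m_z$ be the number of those vertices that have had rank $a$. Measure both just before this record. Then $\sum_z\omega_z\le2W$ and $\sum_z m_z\le WN_a$.

Assign each record to a hub of its walk. The contribution of $z$ to $E_a$ is at most $\omega_zm_z$, because no vertex makes the same record twice. It is also at most $\theta_a+\omega_z$, because the $a$-load of $z$ is below $\theta_a$ before each record assigned to it. Use the first bound when $m_z\le M$ and the second otherwise:
$$E_a\le 2WM+\frac{WN_a}{M}\theta_a+2W\le5WM.$$
So at most $(2S+1)E_a/\theta_a\le N_a/2$ vertices are promoted to rank $a+1$. Since $N_{\ell+1}<1$, ranks stay at most $\ell$. The total mass is at most $1+\sum_aE_a/F\le2$, which proves the claim.

Finally, $F$ records at least double the mass of a vertex. Hence we may take $A=F(\ell+1)$. ∎

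### 4.2 A restricted structure under deletions

A *stage* works in a graph that is initially $(W,2S)$-labelled and undergoes only deletions and strikes. It receives terminals and live tracks, called *pieces*, online. Each piece has at most $2S$ underlying edges.

**Lemma 5.** *A stage can maintain a set of live* outputs*, which are tracks of weight at most $S$, and for each terminal $x$ a set $\mathrm{Out}(x)$ of at most $A^2$ outputs, such that:*

*(a) Suppose terminals $x,y$ are joined by a concatenation of $m$ live pieces of total weight $w$, where $w+4m\ell B\le S$. Then they are joined by at most $2\ell+1$ tracks of $\mathrm{Out}(x)\cup\mathrm{Out}(y)$ of total weight at most $w+4m\ell B$.*

*(b) Each vertex is interior to at most $A^2$ current outputs.*

*(c) With $k$ terminals and $f$ deletions and strikes, at most $3SA^2(k+f)$ outputs are created. The total time is $\mathrm{poly}(\ell,S,W)\cdot(k+f+\#\text{pieces})$.*

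*Proof.* The stage runs its own copy of Lemma 4 on its initial graph. A track is *canonical* if its weight is at most $S$, its ends are distinct, and no interior vertex outranks either end. After each change, we apply the following rules until none applies.

**Parts.** Cut each live piece at every position whose rank exceeds all earlier ranks or all later ranks. This makes at most $2\ell$ cuts. Every resulting part with distinct ends and weight at most $S$ is canonical, and becomes a *candidate* for its pair of ends. Whenever a rank on the piece changes, cut the original piece again.

**Witnesses.** Each pair keeps its candidates in a heap, from which dead and non-canonical tracks are removed lazily. It also has at most one *witness*. A witness is discarded when it dies or when any rank on it changes.

If the best candidate is lighter than the witness, or there is no witness, we try to install the candidate. Each interior vertex observes both ends, and each end observes the other end if the ranks permit. If any rank changes, we abandon the attempt immediately. Otherwise the candidate becomes the witness.

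**Wedges.** Suppose $\{y,a\}$ and $\{y,b\}$ have witnesses, where $a\ne b$ and $\lambda(y)\le\min(\lambda(a),\lambda(b))$. Their concatenation is a candidate for $\{a,b\}$ if its weight is at most $S$. It is generated when the later of the two witnesses is installed.

**Links.** For each witness of weight $s$ from $y$ to $y'$ with $\lambda(y)\le\lambda(y')$, ensure that there is a *link* with key $(y,y',s)$. A new link stores this track, and it survives the death of the track.

A link is *valid* while $\lambda(y)\le\lambda(y')$ and none of its interior vertices outranks $y$. An invalid link is deleted. If an interior vertex outranks $y$, then before the deletion $y$ observes an interior vertex of maximum rank.

**Searches.** When all links are valid, each terminal $x$ observes itself and every vertex reachable from it by a directed path of links of weight at most $S$. Validity makes these observations legal. A search is restarted if it changes a rank. It is repeated whenever a link out of a vertex of $\mathrm{Seen}(x)$ is created.

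**Outputs.** Every pair contained in $\mathrm{Seen}(x)$ for some terminal $x$ keeps at most one output. A dead output is removed. The current witness becomes the output if there is no output or if the witness is strictly lighter. *Outputs change for no other reason.* The set $\mathrm{Out}(x)$ consists of the outputs of the pairs in $\mathrm{Seen}(x)$.

*Property (a).* Cutting the pieces adds at most $4m\ell B$. Drop the parts with equal ends, and replace the others by witnesses.

Suppose a junction $v$ has rank at most that of both neighboring junctions. If the neighbors coincide, remove both tracks at $v$. Otherwise, replace them by the witness between the neighbors, which is no heavier by the wedge rule.

When no such junction remains, the ranks strictly increase, repeat at most once, and then strictly decrease. Thus at most $2\ell+1$ witnesses remain. The nondecreasing portion is reachable from $x$ by links, and the rest is reachable from $y$. Replacing these witnesses by outputs proves (a).

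*Property (b).* If $z$ is interior to a track that was ever a witness, both ends of the track lie in $\mathrm{Seen}(z)$. This proves (b), and the same bound for current witnesses.

*Number of outputs.* By (b), a strike kills at most $A^2$ outputs. A track containing a deleted edge either is that edge or has an end of the edge in its interior. So a deletion kills at most $2A^2+1$ outputs. The same bounds hold for witnesses. At most $kA^2$ pairs have outputs. Between deaths, the weight of a pair's output strictly decreases, so the pair has at most $S$ outputs in that time. This gives the bound in (c).

*Time.* Let $v\le k+(2S+1)\cdot\#\text{pieces}$ be the number of vertices encountered. There are at most $\ell v$ promotions, and therefore at most $\ell v$ abandoned installations. Each piece is cut $O(S\ell)$ times.

At most $Av$ pairs ever have witnesses. A pair loses its witness at most $2\ell$ times because an end is promoted, and each promotion discards at most $A^2$ other witnesses. Hence there are $O(SA^2(\ell v+f))$ installations. Each generates at most $2A$ wedges, since $a,b\in\mathrm{Seen}(y)$ in the wedge rule.

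A vertex $y$ has at most $AS$ link keys. Fix one. When its link is deleted, there are two possibilities. Either $y$ was promoted during the life of the link, or $y$ holds a record $(z,a)$ such that $z$ was promoted to rank $a$ during that life. These lives are disjoint, so the key is deleted at most $\ell+A$ times.

It follows that each terminal repeats its search $\mathrm{poly}(\ell,S,A)$ times. It restarts at most $A$ times, because each restart makes a record. Each search visits at most $A$ vertices. Deaths are reported through pointers from steps to the tracks containing them, at a cost charged to the creation of those tracks. ∎

### 4.3 Handling insertions

*Proof of Theorem 2.* For $j=0,\dots,\ell$, let $I_j$ be the dyadic interval of $2^{\ell-j}$ ticks that contains the latest tick. Put $I_{-1}=I_0$. The *tier* of an edge is the least $j$ such that the edge was inserted no later than the first tick of $I_j$.

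Stage $j$ starts afresh on the current graph after the first tick of $I_j$. Its terminals are the vertices named by the ticks of $I_{j-1}$ so far. They include both ends of every edge of tier at least $j$, and they are also terminals of all stages of smaller index.

Apply Lemma 2 to the tiers of the underlying edges of each live input. This cuts the input into at most $2\ell+1$ *portions*. The tier of a portion is the largest tier of its edges. Both ends of a tier-$j$ portion are terminals of stage $j$. When $I_j$ ends, we cut again every live input that contained an edge of tier $j$.

Stage $j$ receives two kinds of pieces:

- the portions of tier $j$;
- if $j\ge1$, every current and future track in the set $\mathrm{Out}(x)$ of stage $j-1$, for each terminal $x$ of stage $j$. Each such track is passed only once.

Let $\Gamma$ consist of the outputs of all current stages.

Put $e=4\ell(2\ell+1)B$. Suppose two terminals $x,y$ of stage $j$ are joined by $m$ live portions of tier at most $j$ and total weight $w$. We claim that they are joined by at most $2\ell+1$ tracks of $\mathrm{Out}(x)\cup\mathrm{Out}(y)$ in stage $j$, of weight at most $w+m(j+1)e$, provided this is at most $S$.

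Each maximal run of portions of tier below $j$ joins two terminals of stage $j$. By induction on $j$, we can replace it by at most $2\ell+1$ pieces of stage $j$. These replacements add at most $mje$ in total and leave at most $m(2\ell+1)$ pieces. Lemma 5(a) adds at most $me$, which proves the claim.

Now consider $H$ concatenated inputs. They yield $m\le H(2\ell+1)$ portions, at an extra cost of at most $4H\ell B$. Apply Lemma 2 to the tiers of these portions, and apply the claim to each part. We obtain at most $(2\ell+1)^2$ outputs. The total error is at most
$$4H\ell B+H(2\ell+1)(\ell+1)e\le80H\ell^4B.$$
A query makes $x$ and $y$ terminals of stage $\ell$, so the claim applies there to the whole concatenation. We answer by running Dijkstra's algorithm on $\mathrm{Out}(x)\cup\mathrm{Out}(y)$. This proves (a). Property (b) follows from Lemma 5(b).

Each tick supplies $O(\ell)$ terminals over all stages, and each deletion or strike affects $\ell+1$ stages. Lemma 5(c) therefore bounds the number of outputs by $O(\ell SA^2U)$.

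A new terminal imports at most $A^2$ tracks, and the later growth of its set $\mathrm{Seen}$ imports at most $A^2$ more. Every other import is charged to the creation of an output. An edge has tier $j$ during at most two intervals $I_j$, so each input is cut $O(S\ell)$ times. The time bound now follows from Lemma 5(c). ∎

## 5 A Fully Dynamic Oracle with $(1+\epsilon)$ Stretch

We work in phases. If a phase starts with $m$ edges, let $T=2^J$ be the least power of two that is at least $2(n+m)$. The phase begins with the empty graph and lasts for $T$ operations, of which the first $m$ insert the existing edges. Recall that $m\le n\cdot\mathrm{poly}(h)$ [Kos84].

Assume that $h\le n$ and that $n$ exceeds a suitable constant. Set
$$\ell=\lceil\log(n\Phi/\epsilon)\rceil^2,\qquad K=8\ell,\qquad \eta=1/\lceil400\ell^3/\epsilon\rceil .$$
Let $p\ge2$ be the least integer with $K^p\ge12800\ell^8/\eta$. For each *scale* $i$, define
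$$D_i=K^{i-1},\qquad \delta_i=D_i/K^p,\qquad q_i=\frac{\eta\delta_i}{10\ell},\qquad S=4D_i/q_i .$$
The integer $S$ does not depend on $i$. Scale $i$ handles distances up to $D_i$, and all its weights are multiples of $q_i$. We use the scales $1,\dots,I$, where $I\le\ell$ is least with $D_I\ge n\Phi$.

From now on, $\tilde O$ hides $\mathrm{poly}(h,\ell,1/\epsilon)$. We must process a phase in $\tilde O(T)$ time. Note that $J\le\ell$ and that any fixed bound $\tilde O(T)$ is below $2^\ell$.

### 5.1 Epochs and centers

For $a=0,\dots,J$, an *$a$-epoch* is a dyadic interval of $2^{J-a}$ operations. Let $G^a$ consist of the present edges that were inserted no later than the first operation of the current $a$-epoch. Write $d^a$ for its distances. Then
$$G^0\subseteq\dots\subseteq G^J=G,$$
and $G^a$ only loses edges within an $a$-epoch.

The *age* of an edge is the least $a$ such that the edge belongs to $G^a$. Let $X^a$ be the set of ends of the edges that have age $a$ at the start of the current $a$-epoch. These vertices are the *centers* of age $a$.

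Let $R^a$ be the set of ends of all edges inserted during the current $(a-1)$-epoch, including its future. For $a=0$, use the whole phase. We have $X^a\subseteq R^a$, $R^{a+1}\subseteq R^a$ and $|R^a|\le4\cdot2^{J-a}$.

Fix an $a$-epoch and a scale $i>p$, and write $\delta=\delta_i$. Each $c\in X^a$ draws a shift $\sigma_c$, equal to $\delta$ times an independent variable as in Lemma 3. Define
$$\psi(y)=\min_{c\in X^a}\bigl(d^a(y,c)-\sigma_c\bigr).$$
This function is 1-Lipschitz in $G^a$ and never decreases during the epoch. A center $c$ is *close* to $y$ if
$$d^a(y,c)\le3\ell\delta\quad\text{and}\quad d^a(y,c)-\sigma_c\le\psi(y)+7\delta .$$

**Lemma 6.** *With high probability, the following holds for every scale and epoch. All shifts are at most $\ell\delta$, and only $O(\ell^2)$ centers are ever close to any given vertex.*

*Proof.* The graphs $G^a$ are independent of the shifts. By Lemma 3 and a union bound, all shifts are at most $\ell\delta$, and for every vertex $y$ and every time, at most $2^9\ell$ centers satisfy $d^a(y,c)-\sigma_c\le\psi(y)+8\delta$.

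If some center is close to $y$, then $\psi(y)\in[-\ell\delta,3\ell\delta]$. Divide this range into $O(\ell)$ intervals of length $\delta$. Fix one, and let $t$ be the first time at which $\psi(y)$ lies in it. Distances only grow. So any center that is close while $\psi(y)$ lies in this interval was among the at most $2^9\ell$ centers counted at time $t$. ∎

We condition on this event. The rest of the argument is deterministic.

### 5.2 Oracle construction

For each $g=0,\dots,J$ and each scale $i$, we keep a multigraph $Q^{g,i}$ on $V(G)$ with two kinds of edges.

- The *graph edges* are those of $G^g$, with weights rounded up to multiples of $q_i$.
- The *memberships* join a vertex $x$ to a center $c\in X^a$. Such an edge has age $a$ and weight $2\ell\delta_i$. It belongs to $Q^{g,i}$ for all $g\ge a$.

A membership is deleted at the latest when its epoch ends. It carries a fixed *bound* $b$, and we maintain
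$$x\in R^a,\qquad d^a(x,c)\le b\le2\ell\delta_i,\qquad b-\sigma_c\le\psi(x)+5\delta_i. \tag{1}$$
Within an epoch, only the inequality $d^a(x,c)\le b$ can cease to hold. The *monitors* of Section 5.3 delete memberships so as to preserve it.

We run Theorem 2 on $Q^{g,i}$, measuring weights in units of $q_i$, and call its set of tracks $\Gamma^{g,i}$. Put $\Gamma^{g,0}=\emptyset$. The inputs are the graph edges of weight at most $D_i$, together with a *conversion*, defined below, of each track of $\Gamma^{g,i-1}$.

**Probes.** We also run a separate exact oracle, as described after Theorem 2, on each graph $\Gamma^{g,i}$ together with one apex vertex.

Scale $i>p$ uses the exact oracles of the smaller scale $i'=i-p+1$, for which $D_{i'}=8\ell\delta_i$. In the oracle for $\Gamma=\Gamma^{a,i'}$, the apex is joined to each $c\in X^a$ by an edge of weight $3\ell\delta_i-\sigma_c$. A query to this oracle is a *probe*. A path of weight at most $2\ell\delta_i$ between ordinary vertices avoids the apex.

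Let $\gamma=32\ell^2\eta\delta_i\le\delta_i/(12\ell)$. Lemma 10 below, applied to scale $i'$, gives
$$d^a(x,y)\le d_\Gamma(x,y),\qquad d_\Gamma(x,y)\le d^a(x,y)+\gamma\ \text{ if } d^a(x,y)\le8\ell\delta_i. \tag{2}$$

**Converting a track.** Divide the steps of a track of $\Gamma^{g,i-1}$ greedily into blocks of weight at most $\delta_i$. A heavier step forms a block by itself. Such a step must be a graph edge, and we replace it by its copy in $Q^{g,i}$. For $i\le p$ we have $\delta_i<1$, so all blocks are of this kind.

Split every other block into *groups* by applying Lemma 2 to the ages of its steps. Consider a group from $x$ to $y$ whose largest age is $a$.

1. Probe from $x$ to the apex in the oracle for $\Gamma^{a,i'}$. Let $c$ be the center preceding the apex on the returned path.
2. For $v\in\{x,y\}$, if the age-$a$ membership $vc$ is absent, create it with bound $d_\Gamma(v,c)+\delta_i$, found by a probe.
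3. Replace the group by a new turn $x,c,y$ of age $a$. Its weight is the weight of the group, rounded up to a multiple of $q_i$. This is at most $\delta_i$.

An edge *depends* on itself. A turn depends on its two memberships and on everything on which the steps of its group depend. A step dies when one of its dependencies is deleted. We implement this by direct pointers, so that each step is killed once. The *location* of a membership $vc$ is $v$, and the location of a graph edge is a fixed one of its ends.

**Processing an operation.** First delete the memberships of the epochs that have ended, and the graph edge if the operation is a deletion. Then, for $i=1,\dots,I$, perform each of the following for all $g$.

1. Draw shifts and replace apex edges for new epochs. Run the monitors of scale $i$.
2. Insert the edges that have entered $G^g$, and supply the corresponding inputs.
3. Convert every track of $\Gamma^{g,i-1}$ that lacks a live conversion, and supply the result as an input.
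4. If the operation is a query and $g=J$, pose it to the structure that maintains $\Gamma^{J,i}$.
5. Pass the net changes of $\Gamma^{g,i}$ to its exact oracle, deletions first.

**Answering a query.** Return the smallest weight found in Step 4 over all scales, or $\infty$ if no track is found.

The lemmas below are proved together, by induction on the operations and then on the scale. When scale $i$ is processed, all smaller scales are up to date. In particular, (2) holds, and $\Gamma^{a,i'}$ is $(W',2S)$-labelled with $W'=\tilde O(1)$ by Lemma 9.

### 5.3 Monitoring memberships

Fix an $a$-epoch and a scale $i>p$. Write $\Gamma=\Gamma^{a,i'}$ and $\delta=\delta_i$.

**Lemma 7.** *Suppose that memberships satisfy (1) when they are created. We can maintain $d^a(x,c)\le b$ for every present membership, while deleting a membership during the epoch only if $d^a(x,c)>b-\delta/2$. This takes $\tilde O(U')$ time and probes, where $U'$ counts the memberships created and the changes to $\Gamma$ during the epoch.*

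*Proof.* **Claims.** Each center $c$ has forests $F_0,\dots,F_\ell$. Their nodes are *claims* $(y,s)$, asserting that $d^a(y,c)\le s$. The value $s$ is a multiple of $q_{i'}$ in $[0,2\ell\delta]$, so it has at most $S$ possible values. Put $\mu_k=(\ell-k)\gamma$.

To *submit* $(y,s)$ to $F_k$, probe for a shortest $y$–$c$ path in $\Gamma$. If there is none of weight at most $s-\mu_k$, *reject* the claim. Otherwise, follow the path from $y$. At a vertex $y'$ reached after weight $w$, create the claim $(y',s-w)$ and make it the parent of the preceding claim. Stop upon attaching to a claim that is already in $F_k$. Every claim $(y,s)$ of $F_k$ thus satisfies, at its creation,
$$d^a(y,c)\le s-\mu_k. \tag{3}$$

Each membership $xc$ with bound $b$ submits $(x,b)$ to $F_0$. A claim whose parent edge leaves $\Gamma$ becomes an *orphan*. An orphan of $F_k$ is submitted to $F_{k+1}$. We call the memberships the *clients* of $F_0$, and the submitted orphans of $F_k$ the clients of $F_{k+1}$.

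A client *fails* if its submission is rejected or if its copy in the receiving forest fails. A failed membership is deleted.

**Failures.** All centers share a growing set $Y$ of *marked* vertices. We mark the location of every membership, and both ends of every edge that enters or leaves $\Gamma$ after the first operation of the epoch. Each vertex also has a counter, and it is marked when the counter reaches $\theta=(4SW')^2$.

Suppose an orphan at $y'$ fails. As long as it has a descendant at a marked vertex, choose one, say at $y$, with only unmarked vertices strictly between the two. If the ordered pair $(y,y')$ has not been *registered* in this epoch, register it and increment the counters of those intermediate vertices. Then detach the descendant, making it an orphan.

Finally, delete the failed claim and its remaining descendants. Every client is at a marked vertex, so no copy of a client is among these descendants.

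**Rebuilding.** Let $n_k$ count the submissions to $F_k$ since it was last emptied, with $n_{\ell+1}=0$. Suppose a new orphan of $F_k$ is about to be submitted and $n_{k+1}+1>n_k/2$. Then we instead empty $F_k,\dots,F_\ell$ and resubmit the current clients of $F_k$. This maintains $n_{k+1}\le n_k/2$. Since $n_0\le2^\ell$, no further forest is needed.

**Correctness.** When no work is pending, each claim is at $c$, or has a parent through an edge of $\Gamma$, or has a copy in the next forest. By induction on $s$, and then on decreasing $k$, all claims are true.

If an orphan $(y,s)$ of $F_k$ is rejected by $F_{k+1}$, then (2) gives
$$d^a(y,c)>s-\mu_{k+1}-\gamma=s-\mu_k.$$
By induction, the same inequality holds if its copy fails. Distances never decrease during the epoch. Hence, by (3), a claim that fails in $F_k$ is never created there again. Likewise, a membership fails only if $d^a(x,c)>b-(\ell+1)\gamma\ge b-\delta/2$.

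**Number of registered pairs.** If the path of a registered pair contains an edge that entered $\Gamma$ during the epoch, then the path is that single edge, since both ends of the edge are marked. There are $O(U')$ such pairs, and they increment no counter.

Every other path has at most $S$ edges and lies in $\Gamma$ as it was at the start of the epoch. Assign its pair to a hub $z$ in that graph. At most $2W'|Y|$ pairs have $z$ as an end.

Let $m_z$ be the number of marked vertices whose labels contain $z$. At most $\min(\theta,m_z^2)\le m_z\sqrt\theta$ of the remaining pairs are assigned to $z$. Since $\sum_zm_z\le W'|Y|$, there are at most $2W'\sqrt\theta\,|Y|$ pairs assigned to hubs.

The counters therefore mark at most $2SW'|Y|/\sqrt\theta=|Y|/2$ vertices. So $|Y|=O(U')$, and $\tilde O(U')$ pairs are registered.

**Time.** Every claim $(y,s)$ satisfies $s-\sigma_c\le\psi(y)+5\delta$. This holds for memberships by (1), passes along paths because $\psi$ is 1-Lipschitz, and persists because $\psi$ never decreases. Together with (3), it shows that $c$ is close to $y$ when the claim is created. By Lemma 6, only $O(\ell^2)$ centers ever have a claim at a given vertex.

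Thus an edge leaving $\Gamma$ creates $\tilde O(1)$ orphans. An orphan created by a failure is determined by a registered pair, a center, a forest index and two values of $s$. Each combination occurs at most once, because a failed claim never returns. In total there are $\tilde O(U')$ orphans.

A rebuild of $F_k$ makes at most $n_k<2(n_{k+1}+1)$ submissions. We charge them to the orphans of $F_k$ that arose since it was last emptied. Each submission uses one probe and creates at most $S$ claims. The deletion of a claim is charged to its creation. ∎

### 5.4 Bounding stretch and time

**Lemma 8.** *A live step of age $a$ and weight $w$ has both ends in $R^a$. Its ends are joined by a walk in $G^a$ of length at most $w$ that visits a vertex of $X^a$ and the locations of all its dependencies.*

*When a turn is created, its middle is close to all these locations, and its new memberships satisfy (1).*

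*Proof.* The first statement is immediate for graph edges, and it follows from (1) for memberships.

For a turn, concatenate the walks of the steps in its group. All these steps have age at most $a$, and one has age exactly $a$. Their ages do not change during the $a$-epoch, and the turn dies when that epoch ends. By Lemma 2, each end of the group is an end of a step of some age $a'\ge a$. It therefore lies in $R^{a'}\subseteq R^a$.

Now consider the creation of a turn $x,c,y$, and write $\delta=\delta_i$. Its walk has length at most $\delta$ and visits $X^a$, so $\psi(v)\le\delta$ for every vertex $v$ on it. The center attaining $\psi(x)$ is therefore within distance $(\ell+1)\delta$ of $x$. By (2), the probe finds a center with $d^a(x,c)-\sigma_c\le\psi(x)+\gamma$. Hence every $v$ on the walk satisfies
$$d^a(v,c)-\sigma_c\le\psi(v)+3\delta,\qquad d^a(v,c)\le(\ell+4)\delta .$$
So $c$ is close to $v$. The bound of a new membership exceeds the true distance by at least $\delta$ and at most $\delta+\gamma$. This gives (1). ∎

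**Lemma 9.** *There are $W,W'=\tilde O(1)$, independent of $g$ and $i$, with the following properties. Once the monitors of scale $i$ have run, $Q^{g,i}$ is $(W,4S^2)$-labelled. The graph $\Gamma^{g,i}$ together with its apex is $(W',2S)$-labelled.*

*Proof.* We apply Lemma 1, with $\delta=\delta_i$. Closeness refers to the current time, to scale $i$, and to centers of any age.

For a graph edge $f$, let $P_f=f$. Let $Z_f$ contain the ends of $f$ and all centers close to them.

For a membership $f$ of age $a$, let $P_f$ be a shortest path in $G^a$ between its ends. Choose at most $2\ell+1$ vertices on $P_f$ such that every vertex of the path is within $\delta$ of one of them along the path. Let $Z_f$ contain all centers close to the chosen vertices. By Lemma 6, $|Z_f|=O(\ell^4)$.

If $f'$ is a membership of age $a'$ with center $c'$, then (1) implies that every $v\in P_{f'}$ satisfies
$$d^{a'}(v,c')\le2\ell\delta,\qquad d^{a'}(v,c')-\sigma_{c'}\le\psi(v)+5\delta,$$
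where $\psi$ is the function of age $a'$. So $c'$ is close to every vertex within distance $\delta$ of $P_{f'}$ in $G^{a'}$.

Suppose $P_f$ meets $P_{f'}$, where $f$ is a graph edge or a membership of age $a\le a'$. Then $c'\in Z_f$; in the second case we use $G^a\subseteq G^{a'}$. Two graph edges meet only at a common end. Lemma 1 now gives $W$.

A walk with at most $2S$ edges in $\Gamma^{g,i}$ expands to a walk with at most $4S^2$ edges in $Q^{g,i}$. A hub of the expanded walk is a junction or is interior to one of its tracks. For each $z\in\mathrm{Lab}(x)$, add to the label of $x$ the ends of the at most $P$ tracks to which $z$ is interior. Add the apex to every label. This gives $W'=W(2P+1)+1$. ∎

Deletions are processed before insertions. Thus Lemma 9 supplies the labelling hypothesis of Theorem 2 at every tick.

**Lemma 10.** *No live track in $Q^{g,i}$ is lighter than the distance between its ends in $G^g$. If $d^g(x,y)\le D_i$, then $\Gamma^{g,i}$ contains an $x$–$y$ walk with at most $(2\ell+1)^2$ edges and weight at most $d^g(x,y)+4i\eta D_i$. A query at scale $i$ achieves the same weight bound.*

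*Proof.* The lower bound follows from Lemma 8. The upper bound is trivial for $i=0$, because $D_0<1$.

For $i\ge1$, greedily divide a shortest path into at most $K$ subpaths of length at most $D_{i-1}$, separated by single edges. Apply the induction hypothesis to the subpaths. We obtain $H\le K((2\ell+1)^2+1)\le80\ell^3$ tracks and edges, of total weight at most
$$d^g(x,y)+4(i-1)\eta D_i\le2D_i.$$

A track of weight $w$ has at most $2w/\delta_i+1$ blocks. Each block is rounded at most $2\ell+1$ times, by at most $q_i$ each time. So conversion adds at most $\eta w+\eta\delta_i$. Over all $H$ inputs, the increase is at most $3\eta D_i$.

Theorem 2(a) adds at most $80H\ell^4\cdot2\ell\delta_i\le\eta D_i$. It applies because the resulting weight is below $Sq_i=4D_i$. ∎

**Lemma 11.** *At most $\tilde O(T)$ tracks enter each $\Gamma^{g,i}$ during a phase, with a bound independent of $i$.*

*Proof.* Fix a scale and an $a$-epoch. A membership $xc$ is created only when $x\in R^a$ and $c$ is close to $x$. At its creation, its bound exceeds $d^a(x,c)$ by at least $\delta_i$. By Lemma 7, this distance grows by at least $\delta_i/2$ before the membership can be created again. So each pair is created $O(\ell)$ times. Summing $O(\ell^3|R^a|)$ over all epochs gives $O(T\ell^4)$ memberships per scale. Hence $Q^{g,i}$ has $\tilde O(T)$ ticks and deletions.

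Now consider the deletion of a graph edge, or of a membership at any scale, with location $v$. By Lemma 8, every scale-$i$ turn that it kills has a middle that was close to $v$ at some time in one of the current epochs. By Lemma 6, there are $O(\ell^3)$ such middles. Thus this deletion amounts to $O(\ell^3)$ strikes, however many turns it kills.

There are $O(T\ell^5)$ such deletions over all scales. Therefore $U=\tilde O(T)$ in Theorem 2(c), which proves the lemma. ∎

*Proof of Theorem 1.* Consider a query with $0<d_G(x,y)<\infty$, and choose $i$ with $D_{i-1}<d_G(x,y)\le D_i$. By Lemma 10, no answer is too small, and the answer at scale $i$ has error at most
$$4\ell\eta K\cdot d_G(x,y)\le\epsilon\, d_G(x,y).$$
If $x$ and $y$ are disconnected, no track joins them.

We next count conversions. A track $\tau$ of $\Gamma^{g,i-1}$ that remains live is converted again only when a membership used by its previous conversion is deleted. Such a membership is located at one of the at most $S+1$ ends of the steps of $\tau$. It belongs to an $a$-epoch in which some step of $\tau$ has age $a$. Each step has age $a$ in at most two $a$-epochs, so there are $O(S\ell)$ relevant epochs. In each of them, a vertex is the location of $O(\ell^3)$ memberships.

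Thus $\tau$ is converted $\tilde O(1)$ times. By Lemma 11, there are $\tilde O(T)$ inputs in total, and creating them takes $\tilde O(T)$ probes.

The $a$-epochs are disjoint for each $a$. So, by Lemmas 7 and 11, the monitors use $\tilde O(T)$ time and probes. Each exact oracle receives $\tilde O(T)$ updates and probes. Its own shortcuts are never passed to another scale.

Theorem 2(c) now bounds the time of each of the $O(\ell^2)$ structures by $\tilde O(T)$. Every completed phase serves at least $T/2$ of the original operations. Summing over the phases, and taking a union bound for Lemma 6, completes the proof. ∎

## A Omitted Proofs

### A.1 Proof of Lemma 1

Put $\pi=1/(4r\log n)$, $\rho=\lceil\ln(4n)/\pi\rceil$ and $t=h^6(4\rho+1)\Delta+2$. All distances in $Q$ in this proof are hop distances.

**Claim.** *$Q$ does not contain $t$ disjoint, pairwise adjacent, connected vertex sets of radius at most $2\rho$.*

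*Proof.* Suppose $X_1,\dots,X_t$ are such sets. Join the centers of $X_a$ and $X_b$ by a path $Q_{ab}$ inside $X_a\cup X_b$ with at most $4\rho+1$ edges. Let $G_{ab}$ be the union of the paths $P_f$ over the edges $f$ of $Q_{ab}$. It is a connected subgraph of $G$ containing both centers.

Call $c\notin\{a,b\}$ *bad* for $\{a,b\}$ if $X_c$ meets $Z_f$ for some edge $f$ of $Q_{ab}$. Each pair has at most $(4\rho+1)\Delta$ bad indices. In a random set of $h^2$ indices, the expected number of bad triples is at most
$$\frac{h^4}{2}\cdot(4\rho+1)\Delta\cdot\frac{h^2}{t-2}<1 .$$
Fix a set with no bad triple. By the hypothesis of the lemma, $G_{ab}$ and $G_{cd}$ are disjoint whenever $a,b,c,d$ are distinct indices in this set.

Rename the indices as $i$ and $(i,j)$, for distinct $i,j\in[h]$. The subgraphs $B_i=\bigcup_{j\ne i}G_{i,(i,j)}$ are connected and pairwise disjoint. The subgraphs $G_{(i,j),(j,i)}$, for $i<j$, are also pairwise disjoint. Each of them meets $B_i$ and $B_j$ and no other $B_k$. This gives a $K_h$ minor of $G$, a contradiction. ∎

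**A random subgraph of small treewidth.** We partition the vertices of $Q$ into *branch sets* while cutting some edges. A *region* is a connected component of the unassigned vertices in the graph of uncut edges. We maintain that the branch sets adjacent to a region, through uncut edges, are pairwise adjacent. Process each region $U$ as follows.

- Suppose $U$ has diameter at most $2\rho$. Choose a vertex of $U$, and take a shortest path in $U$ from it to a neighbor of each adjacent branch set. The vertex and these paths form a new branch set.
- Otherwise, $U$ contains two disjoint balls of radius $\rho$. Choose the center of one that has at most $|U|/2$ vertices. Draw an integer $R\ge0$ with $\Pr[R\ge k]=(1-\pi)^k$. Abort if $R>\rho$. Otherwise, cut the edges of $U$ that leave the ball of radius $R$.

Both steps preserve the invariant. By the claim, fewer than $t$ branch sets are pairwise adjacent, so each branch set has at most $2\rho t+1$ vertices. The earlier neighbors of each branch set form a clique. Hence contracting the branch sets gives a chordal graph with clique number below $t$. It follows that the graph of uncut edges has treewidth less than $t(2\rho t+1)$.

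At most $n$ radii are drawn, so the process aborts with probability at most $n(1-\pi)^\rho\le1/4$. Conditioned on a ball reaching the nearer end of an edge of $U$, that edge is cut with probability at most $\pi$. If it is not cut, the size of its region at least halves. So each edge is cut with probability at most $\pi\log n$. For a fixed walk with at most $r$ edges, the process therefore finishes and leaves the walk uncut with probability at least $1/2$.

**Labels.** We may ignore loops and parallel edges, so there are $n^{O(r)}$ walks to consider. Therefore there are $O(r\log n)$ successful outcomes such that each walk is uncut in at least one of them.

In each outcome, repeatedly removing a centroid bag gives an elimination forest of depth $O(t^2\rho\log n)$. Every connected subgraph contains a vertex that is an ancestor of all its vertices in this forest. Let $\mathrm{Lab}(x)$ consist of the ancestors of $x$, including $x$ itself, in all these forests. Then every walk with at most $r$ edges has a hub, and
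$$|\mathrm{Lab}(x)|=O(rt^2\rho\log^2n)=\mathrm{poly}(h,\Delta,r,\log n).\qquad∎$$
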